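\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Prism}{{\boldsymbol{\Delta}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bO}{\overline{\mathcal{O}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
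\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\qsyn}{\mathrm{qsyn}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sw}{Sw}

\title{Integral $p$-adic vanishing cycles via prismatic crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a regular scheme, proper and flat over the ring of integers $\cO_K$ of a $p$-adic field with residue field $k$. If $X$ is not smooth, its prismatic cohomology is usually not finitely generated, but it carries a connection along the prismatization of $\cO_K$. We prove that twisting this connection by a generic parameter $z$ produces a perfect complex over $W(k)((z))^\wedge_p$, whose Euler characteristic is Bloch's localized self-intersection number. For an isolated singularity we obtain a functorial free module whose rank is the Milnor number. The result is a finitely generated integral theory of vanishing cycles at $\ell=p$, which accounts for the Swan conductor and extends crystalline cohomology. There is no restriction on $p$, on the ramification of $K$, or on the special fiber.
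\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $K$ is a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$. We put $W=W(k)$ and $S=\Spf(\cO_K)$.

For a smooth proper scheme $X$ over $\cO_K$, the prismatic cohomology of Bhatt and Scholze \cite{BS} is a perfect complex, and most of its applications rest on this finiteness. Suppose now that $X$ is regular but has a singular special fiber. For $\ell\neq p$ the degeneration is measured by a finite object, the complex of $\ell$-adic vanishing cycles. Its dimension and Swan conductor are the subject of the Deligne--Milnor formula and of Bloch's conductor formula \cite{Bl,KS,BP}. At $\ell=p$ the usual candidates do not behave in this way. The $p$-adic \'etale vanishing cycles already fail to be constructible for smooth $X$ \cite{BK}. Crystalline cohomology of singular varieties is typically not finitely generated \cite{Bh1}, and prismatic cohomology has the same defect. The logarithmic theories need a log smooth model.

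In equal characteristic there is a standard remedy. Given a function $f$, one twists the de Rham differential by $z\,df$, which amounts to a Fourier transform of the Gauss--Manin connection. See \cite{SS} over $\mathbb C$, \cite{OV,AM} in characteristic $p$, and \cite{La} for the $\ell$-adic counterpart. To imitate this over $\cO_K$ one has to differentiate along the base. The prismatization $S^\Prism$ of Drinfeld \cite{Dr} and Bhatt--Lurie \cite{BL1,BL2} makes this possible. Extending work of Gros--Le Stum--Quir\'os \cite{GLQ}, Liu \cite{Liu} shows for cyclotomic $K$ that every quasi-coherent complex on $S^\Prism$, finitely generated or not, is a module with a single $q$-connection $\partial$. He also describes the prismatic cohomology of local complete intersections in these terms. This suggests asking whether the prismatic cohomology of a degeneration becomes finite once $\partial$ is taken into account. We show that it does when $X$ is regular, and that its size is Bloch's number.

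\begin{notation}\label{not.main}
Fix a Breuil--Kisin prism $(A,(E))=(W[[u]],(E(u)))$ for $\cO_K$, with the operator $\partial$ of Proposition \ref{prop.connection}. If $\cO_K=W[\zeta_{p^{\alpha+1}}]$ with $p>2$ or $\alpha>0$, one may instead take $(W[[q-1]],([p]_{q^{p^\alpha}}))$ with Liu's $q$-connection. Let
\[
\Lambda=W[[z]][1/z]^\wedge_p ,
\]
a complete discrete valuation ring with uniformizer $p$ and residue field $k((z))$. For a qcqs $\cO_K$-scheme $Y$, let $C_j=\RG_\Prism(\widehat Y/A)/E^j$ and put
\[
\Phi(Y)=\operatorname*{Rlim}_j\ \fib\bigl(\partial-z: C_j[[z]]\to C_j[[z]]\bigr)\hot_{W[[z]]}\Lambda .
\]
This is a contravariant functor of $Y$. We call it the \emph{prismatic vanishing cohomology}.
\end{notation}

For $X$ regular, connected of dimension $d$, proper and flat over $\cO_K$, let
\[
b(X)=(-1)^d\deg\bigl(c^{X}_{d,X_k}(\Omega^1_{X/\cO_K})\cap[X]\bigr)
\]
be Bloch's localized self-intersection number of the diagonal \cite{Bl}.

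\begin{theorem}[Finiteness and the conductor formula]\label{thm.main}
Let $X$ be a regular connected scheme of dimension $d$, proper and flat over $\cO_K$.
\begin{enumerate}
\item $\Phi(X)$ is a perfect complex of $\Lambda$-modules. It vanishes if $X$ is smooth over $\cO_K$.
\item $\sum_i(-1)^i\rank_\Lambda H^i(\Phi(X))=b(X)$.
\item If the non-smooth locus of $X$ has dimension $s\geq0$, then $H^i(\Phi(X))=0$ for $|i-d|>s$, and $H^{d-s}(\Phi(X))$ is free.
\end{enumerate}
\end{theorem}

\begin{theorem}[A Milnor formula at $p$]\label{thm.local}
Assume that $k$ is algebraically closed. Let $U$ be a regular flat $\cO_K$-scheme of finite type and of pure dimension $d$, smooth outside a closed point $x$ of its special fiber. Put $R=\widehat{\cO}_{U,x}$. Then $\Phi(\Spec R)$ is concentrated in degree $d$, where it is a free $\Lambda$-module of rank
\[
\mu=\len\, \mathcal{E}xt^1(\Omega^1_{U/\cO_K},\cO_U)_x .
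\]
\end{theorem}

The $\ell$-adic formulas of Beraldo--Pippi \cite{BP}, Bloch \cite{Bl} and Kato--Saito \cite{KS} compute $\mu$ and $b(X)$. Combining them with the two theorems shows that wild ramification contributes to the rank of $\Phi$.

\begin{corollary}\label{cor.ladic}
Assume that $k$ is algebraically closed, and let $\ell\neq p$.
\begin{enumerate}
\item In Theorem \ref{thm.local}, let $V$ be the space of $\ell$-adic vanishing cycles at $x$. Then $H^d(\Phi(\Spec R))$ has rank $\dim V+\Sw(V)$.
\item In Theorem \ref{thm.main}, assume that $d=2$ or that the reduced special fiber has normal crossings. Then $\Phi(X)$ has Euler characteristic
$\chi(X_k)-\chi(X_{\overline K})-\sum_i(-1)^i\Sw H^i(X_{\overline K},\mathbb Q_\ell)$.
\end{enumerate}
\end{corollary}

\begin{remark}\leavevmode
\begin{itemize}
\item The other connected regular proper $\cO_K$-schemes are the smooth proper varieties over $k$. For these, $\Phi$ is crystalline cohomology, up to a Frobenius twist and extension of scalars (Proposition \ref{prop.crys}).
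\item Theorem \ref{thm.local} has content already for $d=1$. It attaches to a finite extension $L/K$, functorially, a free $\Lambda$-module whose rank is the valuation of the discriminant.
\item The number $b(X)$ is known to govern \emph{orders of finite groups} built from derived de Rham cohomology and topological Hochschild homology, by work of Saito, Flach and Morin \cite{Sa,FM,Mo}. These are the closest $p$-adic results that we know. What is new here is the finiteness of $\Phi$, and the appearance of $b(X)$ as a \emph{rank} in characteristic zero.
\item Corollary \ref{cor.ladic} is numerical. We do not prove a degree-by-degree comparison with the $\ell$-adic theory for non-isolated singularities. We also do not prove that the complex $\Phi(X)$ is independent of the choice of $(A,\partial)$.
\end{itemize}
\end{remark}

Let us describe the proof. Let $\cI$ be the ideal of the Hodge--Tate locus in $S^\Prism$. On this locus the twisted complex has finite length, and $b(X)$ arises as an alternating sum of lengths. Theorem \ref{thm.main}, on the other hand, concerns the divisor $p=0$. We pass from one divisor to the other through the Frobenius pullbacks $\cJ_m=(F^m)^*\cI$, which converge to $(p)$.

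For regular $X$, the Nygaard filtration compares absolute prismatic cohomology modulo $\cJ_m$ and modulo $\cJ_{m+1}$, with an error that does not depend on $m$. For $X=\Spec\Z_p$ this is the prismatic form of the argument by which Angeltveit--Gerhardt--Hesselholt \cite{AGH} compute the orders of the groups $\mathrm{TR}^n_*(\Z)$. The lengths therefore grow at most linearly in $m$. If $\Phi(X)/p$ were infinite-dimensional, they would grow like $p^m$. This proves finiteness. The same comparison shows that the Euler characteristic is independent of $m$ once the contribution of the generic fiber is removed. To identify that contribution, we prove that Frobenius is an isogeny modulo $\cJ_m$ even though $X$ is not smooth.

\subsection*{Outline}
Section \ref{sec.recall} collects the facts on prismatic cohomology that we use. Section \ref{sec.fourier} constructs $\partial$ and $\Phi$. Section \ref{sec.isogeny} proves the isogeny statement for local complete intersections with smooth generic fiber. Section \ref{sec.regular} proves Theorems \ref{thm.main} and \ref{thm.local}.

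\subsection*{Notations and conventions}
\begin{itemize}
\item Tensor products, exterior powers, completions and prismatic cohomology are derived. For a complex $M$, we write $M/a$ for the cone of $a$.
\item A complex has \emph{finite length} if its total cohomology does. Its length is the sum of the lengths of its cohomology groups, and $\chi$ is their alternating sum.
\item We write $e=[K:W[1/p]]$, and $\pi$ for a uniformizer of $K$.
\item The letter $X$ always denotes a scheme as in Theorem \ref{thm.main}. We put $\chi_i=\sum_j(-1)^{i+j}\dim_KH^j(X_K,\Omega^i)$. This is zero for $i\geq d$.
\end{itemize}

\section{Recollections on crystals and the Nygaard filtration}\label{sec.recall}

A \emph{crystal} is an object $\cE$ of $\mathcal D(S^\Prism)$. Equivalently, it is a compatible family of complete complexes $\cE(B)$ indexed by the bounded prisms $B$ over $\cO_K$ \cite[\S8]{BL2}. Evaluation on $A$ is pullback along an affine faithfully flat cover $\rho:\Spf(A)\to S^\Prism$. We write $\cO\{n\}$ for the Breuil--Kisin twists, $F$ for the Frobenius of $S^\Prism$, $\bO=\cO/\cI$ and $\cJ_m=(F^m)^*\cI$.

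\begin{lemma}\label{lem.lines}
The following identities hold, already over $\Z_p$.
\begin{enumerate}
\item $F^*\cO\{1\}\simeq\cI^{-1}\{1\}$, $\ \bO\{1\}\simeq\cI/\cI^2$, and $\bO\{p\}/p\simeq\bO/p$.
\item Modulo $p$, we have $\cJ_m=\cI^{p^m}\simeq\cO\{(1-p)p^m\}$.
\item If $m\geq1$ and $p^m\geq r$, then $\cJ_m+\cI^r=(p)+\cI^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) see \cite[\S\S2.5, 3.5]{BL1}. Modulo $p$, the functor $F^*$ raises line bundles to the $p$-th power, so (1) gives (2). Since $\delta(E)$ is a unit, induction shows that $\varphi^m(E)\in E^{p^m}+pA^\times$ for $m\geq1$. This gives (3).
\end{proof}

\begin{construction}
For a qcqs scheme or $p$-adic formal scheme $Y$ over $\cO_K$, let $\cH_Y$ be the crystal $B\mapsto\RG_\Prism(Y_{\overline B}/B)$. It has a Frobenius $F^*\cH_Y\to\cH_Y$. By the Hodge--Tate comparison \cite{BS}, $\cH_Y/\cI$ has an exhaustive increasing filtration with
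\begin{equation}\label{eq.conj}
\gr_i(\cH_Y/\cI)\simeq\RG(Y,\wedge^iL_{Y/\cO_K})[-i]\hot_{\cO_K}\bO\{-i\},\qquad i\geq0 .
\end{equation}
\end{construction}

For a line bundle $\cL$ on $\Z_p^\Prism$, the complex $\RG(S^\Prism,\cH_X\otimes\cL)$ is the absolute prismatic cohomology of $X$ with coefficients in $\cL$. It can be computed on the quasisyntomic site of $\widehat X$ \cite[\S4.4]{BL1}. On that site let $\cN^{\geq i}$ be the Nygaard filtration and $\cN^i$ its graded pieces, and put $\cN^i(X)=\RG_\qsyn(X,\cN^i)$. The sheaf $\cN^0$ is the structure sheaf.

\begin{proposition}[Bhatt--Lurie, Bhatt--Mathew]\label{prop.nygaard}\leavevmode
\begin{enumerate}
\item $\cN^i(X)$ has a finite filtration with graded pieces $\RG(X,\wedge^iL_{X/W})[-i]$ and
\[
\bigl(\RG(X,\wedge^jL_{X/W})/(i-j)\bigr)[-j-1],\qquad 0\leq j<i .
\]
\item There is an $n_0$ such that, for all $n\geq n_0$ and all $\cL=\cO\{n'\}$, Frobenius induces semilinear isomorphisms
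\begin{gather*}
\cN^n(X)\simeq\RG(S^\Prism,\cH_X\otimes\bO\{n\}),\\
\RG_\qsyn(X,\cN^{\geq n}\otimes\cL)\simeq\RG(S^\Prism,\cH_X\otimes\cI^n\otimes F^*\cL).
\end{gather*}
\end{enumerate}
\end{proposition}

Part (1) follows from \cite[Remark 5.5.8]{BL1}; see also \cite{Mo}. For (2), see \cite[Proposition 5.7.9 and \S5.8]{BL1}. It also follows from the $F$-smoothness of regular rings \cite[\S4]{BM}. Indeed, on an affine open the Nygaard filtration is complete, and modulo $p$ the fiber of Frobenius on its $i$-th graded piece lies in degrees $\geq i+2$. This fiber is bounded above independently of $i$, so it vanishes for large $i$.

Finally, we use the following expression for Bloch's number, due to Saito. See \cite[Corollary 4.9]{Sa}, \cite[\S\S2.4, 3.4, 5.1]{KS} and \cite[\S3]{FM}.
\begin{equation}\label{eq.bloch}
b(X)=\chi\bigl(\RG(X,\wedge^nL_{X/\cO_K})[-n]\bigr)\qquad\text{for every }n\geq d .
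\end{equation}

\section{A Fourier transform on the prismatization of \texorpdfstring{$\cO_K$}{OK}}\label{sec.fourier}

\subsection{Construction of the connection on a chart}

We need only three properties of $\partial$. In particular we never use a Leibniz rule.

\begin{proposition}\label{prop.connection}
The functor $\cE\mapsto\cE(A)$ has a $W$-linear natural endomorphism $\partial$ with the following properties.
\begin{enumerate}
\item $\RG(S^\Prism,\cE)\simeq\fib(\partial:\cE(A)\to\cE(A))$, naturally in $\cE$.
\item If $H^*(\cE(A))$ is killed by a power of $(p,E)$, then $\partial$ acts on it locally finitely.
\item If $\cE=V\hot_{\cO_K}\bO\{a\}$ for a complex $V$ of $\cO_K$-modules, then $\partial$ is multiplication by an element of $\cO_K$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the $q$-prism this is contained in \cite[\S\S3.2, 3.3]{Liu}. For the Breuil--Kisin prism we lift the Sen operator of \cite{BL1,AHLB}. A similar operator appears in \cite{AKN}.

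The Hodge--Tate locus of $S^\Prism$ is $BG$, where $\cO(G)=\widehat\bigoplus_n\cO_K\cdot a^n/n!$ and the group law is $a+a'+E'(\pi)aa'$ \cite[Proposition 9.5, Example 9.6]{BL2}. The $A$-module $(\rho_*\cO)(A)$ is $(p,E)$-completely flat with reduction $\cO(G)$. So it has a topological basis $b_0=1,b_1,b_2,\dots$ lifting the divided powers.

By adjunction, the functional that takes the coefficient of $b_1$ corresponds to an endomorphism $\nabla$ of the crystal $\rho_*\cO$. It kills the image of $\cO$. Modulo $\cI$ it is the invariant vector field $(1+E'(\pi)a)\,d/da$. As $1+E'(\pi)a$ is a unit, this vector field is surjective on $\cO(G)$ with kernel $\cO_K$. By completeness,
\[
\cO\longrightarrow\rho_*\cO\xrightarrow{\ \nabla\ }\rho_*\cO
\]
is a fiber sequence. Tensor it with $\cE$ and use $\RG(S^\Prism,\cE\hot\rho_*\cO)=\cE(A)$. This defines $\partial$ and proves (1). On $\bO\{a\}$ the operator is an $\cO_K$-linear endomorphism of a free module of rank one, which gives (3).

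The cohomology groups of $\cE(A)/(p,E)$ are representations of $G$ over $\cO_K/p$. They are unions of subrepresentations of finite length, and these are stable under $\partial$ by naturality. So $\partial$ is locally finite on these groups. By d\'evissage the same holds for $\cE(A)/(p^j,E^{j'})$. In the situation of (2), $H^*(\cE(A))$ embeds in the cohomology of such a quotient.
\end{proof}

\subsection{The Fourier transform and the index of \texorpdfstring{$\partial$}{the connection}}

\begin{definition}
For a complex $V$ of $W[\partial]$-modules put
\[
M(V)=\fib\bigl(\partial-z:V[[z]]\to V[[z]]\bigr)\hot_{W[[z]]}\Lambda .
\]
For a crystal $\cE$ put $\Phi(\cE)=\operatorname{Rlim}_jM\bigl((\cE/\cI^j)(A)\bigr)$. This is an exact functor with values in $p$-complete complexes of $\Lambda$-modules, and $\Phi(Y)=\Phi(\cH_Y)$.
\end{definition}

\begin{definition}
A $W[\partial]$-module $V$ is \emph{admissible} if it is killed by a power of $p$, the operator $\partial$ is locally finite, and $\ker\partial$ has finite length. A crystal $\cE$ is \emph{admissible} if $\cE(A)$ is bounded, its cohomology is killed by a power of $(p,E)$, and $\RG(S^\Prism,\cE)$ has finite length.
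\end{definition}

\begin{lemma}\label{lem.index}
Admissible modules form a Serre subcategory of $W[\partial]$-modules. For admissible $V$, the complex $M(V)$ is concentrated in degree $0$, and its length over $\Lambda$ is
\[
\ind(V):=\len(\ker\partial)-\len(\coker\partial).
\]
In particular $M$ is exact on admissible modules, and $\ind$ is additive and nonnegative.
\end{lemma}

\begin{proof}
Let $V$ be killed by a power of $p$, with $\partial$ locally finite. Then $V=V_0\oplus V_1$, where $\partial$ is locally nilpotent on $V_0$ and bijective on $V_1$. We have $M(V_1)=0$. The module $V$ is admissible exactly when $V_0$ is artinian over $W[[\partial]]$, which proves the first assertion. In that case $V_0$ is a finite iterated extension of copies of $k$ and of $k((\partial))/k[[\partial]]$. The first has index $0$ and $M=0$. On the second, $\partial$ is surjective with kernel $k$. Hence $\partial-z$ is surjective on power series with kernel free of rank one over $k[[z]]$, and $M\simeq k((z))$.
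\end{proof}

\begin{proposition}\label{prop.formal}\leavevmode
\begin{enumerate}
\item Let $\cE$ be an admissible crystal. Then the modules $H^i(\cE(A))$ are admissible, and $H^i(\Phi(\cE))=M(H^i(\cE(A)))$. Moreover
\[
\len\Phi(\cE)\leq\len\RG(S^\Prism,\cE),\qquad \chi(\Phi(\cE))=\chi(\RG(S^\Prism,\cE)).
\]
\item $\Phi$ vanishes on perfect crystals and on the crystals $V\hot_{\cO_K}\bO\{a\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $H^i=H^i(\cE(A))$. Proposition \ref{prop.connection} gives local finiteness and exact sequences
\[
0\to\coker(\partial|H^{i-1})\to H^i(S^\Prism,\cE)\to\ker(\partial|H^i)\to0 .
\]
So $H^i$ is admissible. The tower $(\cE\otimes\cI^j)(A)$ is uniformly bounded and has pro-zero cohomology. The same is then true after applying $M$, so $\Phi(\cE)=M(\cE(A))$. The remaining assertions follow from Lemma \ref{lem.index} and the exact sequences.

(2) If $\cE$ is perfect, then $\cE(A)/(p,E^j)$ has finite length, so its cohomology has index zero. Thus $\Phi(\cE)/p=0$. On $V\hot\bO\{a\}$ the operator $\partial-z$ is multiplication by $c-z$ with $c\in\cO_K$, and this is a unit of $\cO_K\otimes_W\Lambda$. The same applies to the twists of this crystal by powers of $\cI$, so $\Phi$ vanishes on it.
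\end{proof}

\begin{proposition}\label{prop.crys}
Let $Z$ be smooth and proper over $k$, viewed as an $\cO_K$-scheme. Then $\Phi(Z)\simeq(\varphi_W^{-1})^*\RG_{\mathrm{crys}}(Z/W)\otimes_W\Lambda$.
\end{proposition}

\begin{proof}
The map $Z^\Prism\to S^\Prism$ factors through $\Spec(k)^\Prism=\Spf(W)$. Hence $\cH_Z=\RG_\Prism(Z/W)\otimes_W\cH_{\Spec k}$. By the crystalline comparison we may assume that $Z=\Spec k$. On $\Spf(W)$ we have $\cI=(p)$, so $\Phi(Z)=M(\cH_Z(A))$. The fiber of $\partial-z$ on $\cH_Z(A)[[z]]$ is $z$-complete, and modulo $z$ it is $\RG(S^\Prism,\cH_Z)=W$. It is therefore free of rank one over $W[[z]]$.
\end{proof}

\section{Local complete intersections with smooth generic fiber}\label{sec.isogeny}

For a singular model the filtration \eqref{eq.conj} is infinite. Its high graded pieces are torsion, but their completed union could still contribute after inverting $p$. We show that this happens neither on the Hodge--Tate locus nor on its Frobenius preimages.

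\begin{theorem}\label{thm.isogeny}
Let $Y$ be a flat local complete intersection of finite type over $\cO_K$, with generic fiber smooth of pure dimension $\nu$. The cones of
\[
\Fil_\nu(\cH_Y/\cI)\to\cH_Y/\cI\qquad\text{and}\qquad (F^*\cH_Y)/\cJ_m\to\cH_Y/\cJ_m\quad(m\geq1),
\]
evaluated on $A$, are bounded complexes whose cohomology is killed by a power of $p$.
\end{theorem}

Boundedness follows from \eqref{eq.conj}. Indeed, for a derived quotient of a polynomial ring in $N$ variables by finitely many equations, $\wedge^iL[-i]$ has Tor-amplitude in $[0,N]$ for every $i$. A derived $p$-complete module that is $p$-power torsion is killed by a single power of $p$ \cite{Bh2}. So it is enough to show that the cones vanish after inverting $p$.

Let $C$ be a completed algebraic closure of $K$, and choose a map of prisms $A\to A_{\inf}=A_{\inf}(\cO_C)$. The discrete valuation ring $A/\varphi^m(E)$ is a direct summand of the module $A_{\inf}/\varphi^m(E)$. We may therefore extend scalars to $A_{\inf}$. For a qcqs derived $p$-adic formal scheme $Y$ over $\cO_C$ we write
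\[
\Prism_Y=\RG_\Prism(Y/A_{\inf}),\qquad \cF_m(Y)=\bigl(\Prism_Y/\varphi^m(E)\bigr)[1/p]\quad(m\geq0).
\]
The functor $\Prism$ takes derived fiber products to completed tensor products, as one checks using the Hodge--Tate comparison. Each $\cF_m$ satisfies descent for finite Zariski covers.

\subsection{Admissible blow-ups}

Let $a_0,\dots,a_r$ be functions on $Y$ which generate an ideal containing a power of $p$. The associated \emph{admissible blow-up} is the derived pullback of the blow-up of $\mathbb A^{r+1}$ at the origin along $(a_i):Y\to\mathbb A^{r+1}$. For $Y=\Spf R$, its $i$-th chart is the derived quotient $R\langle y_j\rangle_{j\neq i}/(a_iy_j-a_j)$. A \emph{rig-point} of $Y$ is a map $\Spf V\to Y$, where $V$ is a $p$-complete valuation ring in which $p\neq0$. Rig-points lift uniquely to admissible blow-ups.

\begin{lemma}\label{lem.blowup}
The functor $\cF_m$ inverts the following maps.
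\begin{enumerate}
\item Admissible blow-ups.
\item Quasi-compact open immersions $U\subset Y$ through which all rig-points of $Y$ factor.
\item The projection $V_Y(J)\to Y$. Here $Y=\Spf R$, the $N\times N$ matrix $J$ over $R$ is invertible over $R[1/p]$, and $V_Y(J)=\Spf R\langle y_1,\dots,y_N\rangle/(Jy)$ is the derived zero locus.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $p$ is nilpotent on $Y$. Then it is nilpotent in $\Prism_Y/E$. Since $\varphi^m$ induces a ring map $\Prism_Y/E\to\Prism_Y/\varphi^m(E)$, we get $\cF_m(Y)=0$.

(1) The functor $\Prism$ takes the blow-up square of the origin in $\mathbb A^{r+1}$ to a cartesian square. By the Hodge--Tate comparison, this is the classical blow-up formula for Hodge cohomology. The same then holds for the pullback of the square to $Y$. In that pullback, $p$ is nilpotent on the center and on the exceptional divisor.

(2) Let $y\in Y\smallsetminus U$. Suppose that $p$ is not nilpotent in the local ring at $y$. Choose a prime of that ring not containing $p$, and a valuation ring dominating the quotient. Its $p$-completion is a rig-point centered at $y$, contrary to the hypothesis. So $p$ is nilpotent near $y$. Thus $Y=U\cup U'$ with $U'$ a quasi-compact open on which $p$ is nilpotent. Now use the Mayer--Vietoris sequence.

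(3) If $J=(a)$, then $V_Y(J)$ is a chart of the admissible blow-up defined by $(a,0)$, and it contains all rig-points. In general, by (1) and Zariski descent, we may blow up the entries of $J$ and assume that one entry $a$ divides the others. Row and column operations then give $J=\mathrm{diag}(a,J')$. Hence $V_Y(J)=V_{V_Y(J')}(a)$, and we conclude by induction on $N$.
\end{proof}

\begin{proposition}\label{prop.split}
Let $T$ be a $p$-complete $p$-torsion-free $\cO_C$-algebra, and let $Y$ be the derived zero locus of $f=(f_1,\dots,f_N)$ in $\Spf T\langle x_1,\dots,x_N\rangle$. Let $s_1,\dots,s_l\in T^N$ be zeros of $f$ such that:
\begin{itemize}
\item the Jacobian matrix $J_j$ of $f$ at $s_j$ is invertible over $T[1/p]$;
\item for $i\neq j$, the coordinates of $s_i-s_j$ generate the unit ideal of $T[1/p]$;
\item every rig-point of $Y$ factors through some $s_j$.
\end{itemize}
Then $(s_j^*)_j:\cF_m(Y)\to\cF_m(\Spf T)^l$ is an isomorphism.
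\end{proposition}

\begin{proof}
Choose $c\geq1$ such that each $p^{c-1}J_j^{-1}$ has entries in $T$, and such that $p^{c-1}$ lies in the ideal generated by the coordinates of $s_i-s_j$ whenever $i\neq j$. The admissible blow-up of $Y$ defined by $(p^c,x-s_j)$ has the chart
\[
U_j=\Spf T\langle y\rangle/\bigl(f(s_j+p^cy)\bigr).
\]
A rig-point lifts to $U_j$ exactly when it factors through $s_j$. Let $Y'$ be the fiber product of these $l$ blow-ups over $Y$, and let $U'_j\subset Y'$ be the preimage of $U_j$. The union of the $U_j'$ contains all rig-points, and their pairwise intersections contain none. By Lemma \ref{lem.blowup},
\[
\cF_m(Y)=\cF_m(Y')=\prod_j\cF_m(U'_j)=\prod_j\cF_m(U_j).
\]
Taylor expansion gives $f(s_j+p^cy)=p^cJ_j\bigl(y+p^cJ_j^{-1}Q(y)\bigr)$, where $Q\in T\langle y\rangle^N$ and $Q(0)=0$. The substitution $y\mapsto y+p^cJ_j^{-1}Q(y)$ is the identity modulo $p$, so it is an automorphism of $T\langle y\rangle$. Hence $U_j\simeq V_{\Spf T}(p^cJ_j)$, with zero section lifting $s_j$. Apply Lemma \ref{lem.blowup}(3).
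\end{proof}

\subsection{Proof of Theorem \ref{thm.isogeny}}

Call an animated $\cO_K$-algebra \emph{standard} if it is a derived quotient
\[
R=\cO_K\langle x_1,\dots,x_N\rangle/(f_1,\dots,f_{N-\nu})
\]
and the maximal minors of the Jacobian matrix generate the unit ideal of $\pi_0R[1/p]$. Completed principal localizations of a standard algebra are standard, and so are the charts of its admissible blow-ups. The completion of $Y$ is locally standard.

\smallskip\noindent\emph{Step 1: reduction to a finite \'etale cover of a ball.}
After inverting $p$, the sources and targets of both maps satisfy finite Zariski descent and are invariant under admissible blow-ups of standard formal schemes. For $\Fil_\nu$ this holds because its graded pieces become the Hodge cohomology of the rigid generic fiber. For the other terms it is Lemma \ref{lem.blowup}. So it suffices to treat $\Spf R$ with $R$ standard. By blowing up the Jacobian minors, we may assume that $dx_1,\dots,dx_\nu$ form a basis of the differentials of the generic fiber.

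Let $\overline R$ be the quotient of $\pi_0R$ by its $p$-power torsion. We may assume that $\overline R\neq0$. The fiber of $R\to\overline R$ is bounded, with finitely generated homotopy groups which vanish after inverting $p$.

We use a trick of Achinger \cite[\S6]{Ach}. By Noether normalization, choose $y_1,\dots,y_\nu\in\pi_0R$ such that $\overline R/\pi$ is finite over $k[y_1,\dots,y_\nu]$. Put
\[
g_i=y_i^{p^c}+\pi x_i .
\]
The map $\cO_K\langle t_1,\dots,t_\nu\rangle\to\overline R$ with $t_i\mapsto g_i$ is finite, because it is finite modulo $\pi$. For large $c$, the matrix expressing the $\pi^{-1}dg_i$ in the basis $dx_1,\dots,dx_\nu$ is congruent to the identity modulo $\pi\overline R$. So the map is finite \'etale after inverting $p$.

From now on $R$ denotes the base change to $\cO_C$. It is an algebra over $P=\cO_C\langle t_1,\dots,t_\nu\rangle$, presented by the $N$ variables $x$ and the $N$ equations $f$ and $g-t$.

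\smallskip\noindent\emph{Step 2: comparison over a perfectoid cover.}
Write $\varphi^*$ for base change along the Frobenius of $A_{\inf}$. Define complete $\Prism_P$-modules
\begin{align*}
Q_0&=\cone\bigl(R\hot_P\Prism_P/E\to\Prism_R/E\bigr),\\
Q_m&=\cone\bigl(\varphi^*\Prism_R\hot_{\varphi^*\Prism_P}\Prism_P\to\Prism_R\bigr)/\varphi^m(E)\qquad(m\geq1).
\end{align*}
Let $T$ be a perfectoid $P$-algebra. Put $R_T=R\hot_PT$ and $Q_m(T)=Q_m\hot_{\Prism_P}\Prism_T$. The Frobenius of $\Prism_T=A_{\inf}(T)$ is bijective. So $Q_0(T)$ is the cone of $R_T\to\Prism_{R_T}/E$, and for $m\geq1$ the complex $Q_m(T)$ is the cone of $\varphi^*\Prism_{R_T}\to\Prism_{R_T}$ modulo $\varphi^m(E)$. These are bounded complexes over $\Prism_T/\varphi^m(E)\simeq T$.

Let $P_\infty=\cO_C\langle t_1^{1/p^\infty},\dots,t_\nu^{1/p^\infty}\rangle$. Choose a faithfully flat finite \'etale $P_\infty[1/p]$-algebra over which $\overline R[1/p]$ splits, and let $T$ be its ring of power-bounded elements. It is perfectoid by almost purity. The module $\overline R$ is perfect over the regular ring $\cO_K\langle t\rangle$, and $R$ differs from its base change by bounded torsion. Hence $R_T[1/p]\simeq T[1/p]^l$.

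The elements $x_i$ generate $\overline R$ over $\cO_K\langle t\rangle$ and are integral over it. Their images under the $l$ projections thus define points $s_j\in T^N$, which satisfy the hypotheses of Proposition \ref{prop.split}. That proposition gives $Q_m(T)[1/p]=0$ for every $m\geq0$. So the cohomology of $Q_m(T)$ is killed by a power of $p$.

\smallskip\noindent\emph{Step 3: descent.}
The inclusion $P_\infty[1/p]\to T[1/p]$ has a linear retraction, which is bounded on $T$. So multiplication by some power of $p$ on $P_\infty$ factors through $P_\infty\to T$. It follows that the cohomology of $Q_m(P_\infty)$ is killed by a power of $p$. As this complex is bounded, some $p^c$ acts on it by zero in $\mathcal D(P_\infty)$.

Let $P^\bullet_\infty$ be the \v Cech nerve of $P\to P_\infty$. The map $\Prism_P\to\Prism_{P_\infty}$ is descendable \cite[Lemma 8.6]{BS}, so
\[
Q_m\simeq\operatorname{Tot}\bigl(Q_m\hot_{\Prism_P}\Prism_{P_\infty^\bullet}\bigr).
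\]
Each term is a completely flat base change of $Q_m(P_\infty)$. The terms are therefore uniformly bounded below and killed by $p^c$. Hence each cohomology group of $Q_m$ is killed by a power of $p$, and $Q_m[1/p]=0$.

\smallskip\noindent\emph{Step 4: conclusion.}
The map $R\hot_P\Prism_P/E\to\Prism_R/E$ factors through $\Fil_\nu$. On graded pieces it is given by $R\otimes_P\Omega^i_P\to\wedge^iL_R$, which is an isomorphism after inverting $p$. Since $Q_0[1/p]=0$, the first assertion follows.

The algebra $P$ is smooth of relative dimension $\nu$, so Frobenius identifies $\cN^{\geq\nu}\varphi^*\Prism_P$ with $E^\nu\Prism_P$ \cite[\S15]{BS}. Thus $\varphi^*\Prism_P\to\Prism_P$ has a $\varphi^*\Prism_P$-linear inverse up to $E^\nu$. The same holds for its base change $\varphi^*\Prism_R\to\varphi^*\Prism_R\hot_{\varphi^*\Prism_P}\Prism_P$. For $m\geq1$, the element $E$ is invertible in $(A_{\inf}/\varphi^m(E))[1/p]$. Since $Q_m[1/p]=0$, the second assertion follows. \qed

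\begin{corollary}\label{cor.torsion}
For $m\geq0$, let $\cP_m=(F^m)^*\Fil_{d-1}(\cH_X/\cI)$, and let $\cT_m$ be the cone of the map $\cP_m\to\cH_X/\cJ_m$ induced by the $m$-th power of Frobenius. Then $\cP_m$ is perfect, and $\cT_m(A)$ is bounded with cohomology killed by a power of $(p,E)$.
\end{corollary}

\begin{proof}
Perfectness follows from \eqref{eq.conj}. The map is a composite of Frobenius pullbacks of the maps in Theorem \ref{thm.isogeny}, and the Frobenius of $A$ is finite flat. So the cohomology of the cone is killed by a power of $p$. It is also killed by $\varphi^m(E)$.
\end{proof}

\section{Regular schemes beyond the Hodge--Tate locus}\label{sec.regular}

Write $\cH=\cH_X$. Fix $n_0\geq d$ such that Proposition \ref{prop.nygaard}(2) holds for both $X$ and $\Spec\cO_K$. For $n\geq n_0$ and $m\geq0$, put
\[
h_m(X,n)=\RG(S^\Prism,\cH\{n\}/\cJ_m).
\]

\subsection{Frobenius preimages of the Hodge--Tate locus}

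\begin{proposition}\label{prop.recursion}
Fix $n\geq n_0$. Each $h_m(X,n)$ has finite length, and this length is $O(m+1)$. Moreover
\[
\chi(h_m(X,n))=\chi(\cN^n(X))-me\sum_i\chi_i .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop.nygaard}(1), $\cN^i(X)$ is a perfect $W$-complex, and the alternating sum of the ranks of its cohomology is $e\chi_i$. It has finite length if $i\geq d$. Frobenius-semilinear isomorphisms preserve lengths, because $k$ is perfect. So the case $m=0$ is Proposition \ref{prop.nygaard}(2).

Let $\cL$ be $\cO\{n\}$ or $\cJ_m\{n\}$. We claim that the Frobenius map
\[
\RG_\qsyn(X,\cN^{\geq n}\otimes\cL)\to\RG(S^\Prism,\cH\otimes\cI^n\otimes F^*\cL)
\]
is an isomorphism. Both sides are $p$-complete, so we may work modulo $p$. There $\cL$ is a Breuil--Kisin twist by Lemma \ref{lem.lines}(2), and Proposition \ref{prop.nygaard}(2) applies.

We have $\cI^n\otimes F^*\cO\{n\}=\cO\{n\}$ and $F^*\cJ_m=\cJ_{m+1}$. Taking cones gives
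\[
h_{m+1}(X,n)\simeq\RG_\qsyn(X,\cN^{\geq n}\otimes\cO\{n\}/\cJ_m).
\]
The right side maps to $h_m(X,n)$. The cone of this map has a finite filtration with graded pieces $\RG_\qsyn(X,\cN^i\otimes\cO\{n\}/\cJ_m)$ for $0\leq i<n$.

Each $\cN^i$ is a module over the structure sheaf $\cN^0$. The line bundles $\cN^0\otimes\cO\{n\}$ and $\cN^0\otimes\cJ_m$ are defined on the quasisyntomic site of $\Z_p$. By descent they come from $\Z_p$, so they are trivial. The map $\cN^0\otimes\cJ_m\to\cN^0$ is thus multiplication by an element of $\Z_p$. On $\cO_C$ its image is generated by the class of $\varphi^{m+1}(E)$ in $A_{\inf}/E$, which is $p$ times a unit. The graded pieces above are therefore the complexes $\cN^i(X)/p$. They have finite length, they do not depend on $m$, and their Euler characteristics are $e\chi_i$. The proposition follows by induction on $m$.
\end{proof}

\begin{corollary}\label{cor.admissible}
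For every $a\in\Z$, the complex $\RG(S^\Prism,\cH\otimes\bO\{a\})$ is perfect over $W$. The crystals $\cH\{n\}\otimes(\cI^a/\cI^{a'})/p$ are admissible for all $n$ and all $a<a'$.
\end{corollary}

\begin{proof}
Perfectness can be tested modulo $p$. By Lemma \ref{lem.lines}(1), the reduction depends only on $a$ modulo $p$, so we may assume that $a\geq n_0$. The second assertion follows by d\'evissage.
\end{proof}

\subsection{Finiteness}

\begin{theorem}\label{thm.finite}
There is an integer $r\geq1$ with the following property. Let $\cL=\cI^a\{n\}$, with $a$ and $n$ divisible by $p$. Let $\cJ$ be $(p)$, or $\cJ_m$ with $m\geq1$ and $p^m\geq r$. Then $\Phi(\cH\otimes\cL/\cJ)$ has finite length, and the length of each cohomology group is independent of $\cL$ and $\cJ$.
\end{theorem}

\begin{proof}
Put $D=\cH(A)/p$ and $H=H^*(D/E)$. For $j\geq1$, define graded $A$-submodules of $H$ by
\[
Z_j=\im\bigl(H^*(D/E^j)\to H\bigr),\qquad B_j=\ker\bigl(E^{j-1}:H\to H^*(D/E^j)\bigr).
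\]
These are the cycles and boundaries of the Bockstein spectral sequence, so that
\[
0=B_1\subset B_2\subset\dots\subset Z_2\subset Z_1=H .
\]
Multiplication by $E^c$ identifies $H$ with the cohomology of $\cH\otimes(\cI^c/\cI^{c+1})/p$ evaluated on $A$. Write $H(c)$ for $H$ with the resulting operator $\partial$. It is admissible by Corollary \ref{cor.admissible}. By naturality, all $Z_j$ and $B_j$ are stable under $\partial$. We write $(Z_j/B_{j'})(c)$ for the corresponding subquotients of $H(c)$.

The trivialization $\bO\{p\}/p\simeq\bO/p$ gives an isomorphism $H(c+p)\simeq H(c)$. On $H$ it is multiplication by a unit of $A$, so it preserves every $Z_j$ and $B_j$. Hence $(Z_j/B_{j'})(c)$ depends only on $c$ modulo $p$. For the same reason it does not change when $\cH$ is replaced by $\cH\otimes\cL$. Put
\[
\varepsilon_j=\sum_{c=0}^{p-1}\ind\bigl((Z_j/B_j)(c)\bigr),
\]
where indices are summed over all cohomological degrees without signs. This is a nonnegative integer.

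We first show that some $\varepsilon_j$ vanishes. Fix $n_1\geq n_0$ divisible by $p$, and let $j=p^m$ with $m\geq1$. The $\cI$-adic filtration on the cohomology of $(\cH\{n_1\}/(p,\cI^j))(A)$ has graded pieces $(Z_{j-c}/B_{c+1})(c)$, for $0\leq c<j$. The $c$-th piece has $(Z_j/B_j)(c)$ as a subquotient. Lemma \ref{lem.index} and Proposition \ref{prop.formal} give
\[
p^{m-1}\varepsilon_{p^m}\ \leq\ \len\Phi\bigl(\cH\{n_1\}/(p,\cI^{p^m})\bigr)\ \leq\ \len\bigl(h_m(X,n_1)/p\bigr).
\]
The second inequality uses $\cJ_m=\cI^{p^m}$ modulo $p$. The right side is $O(m+1)$ by Proposition \ref{prop.recursion}. So $\varepsilon_{p^m}=0$ for large $m$. Fix $r$ with $\varepsilon_r=0$.

Now filter $\Phi(\cH\otimes\cL/\cJ)$ by the complexes $\Phi(\cH\otimes\cI^c\otimes\cL/\cJ)$ for $c\geq0$. This filtration is complete by the definition of $\Phi$. Its finite quotients have finite length, so the associated spectral sequence converges strongly.

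Suppose that $\cJ=(p)$. Since $M$ is exact on admissible modules, the term of filtration degree $c$ on the $r$-th page is
\[
M\bigl((Z_r/B_{\min(r,c+1)})(c)\bigr).
\]
It has finite length and is independent of $\cL$. It vanishes for $c\geq r-1$, because $\varepsilon_r=0$. All later differentials raise the filtration degree by at least $r$, so they are zero. This proves the theorem for $\cJ=(p)$.

For any filtered complex, the $r$-th page is the image of
\[
H^*(\Fil^c/\Fil^{c+r})\to H^*(\Fil^{\max(0,c-r+1)}/\Fil^{c+1}).
\]
In our case this involves $\cO/\cJ$ only through $\cO/(\cJ,\cI^r)$. By Lemma \ref{lem.lines}(3), the $r$-th page for $\cJ_m$ is therefore the same as the one for $(p)$. In particular it vanishes for $c\geq r-1$, and the spectral sequence degenerates as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}(1)]
The complex $\Phi(X)$ is $p$-complete, and $\Phi(X)/p$ has finite length by Theorem \ref{thm.finite}. So $\Phi(X)$ is perfect. If $X$ is smooth, then $\cH$ is perfect and $\Phi(X)=0$ by Proposition \ref{prop.formal}.
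\end{proof}

\subsection{The conductor formula}

\begin{proposition}\label{prop.euler}
For $n\geq n_0+d$ and every $m\geq0$, the complex $\Phi(\cH\{n\}/\cJ_m)$ has finite length, and its Euler characteristic is $b(X)$.
\end{proposition}

\begin{proof}
Consider the fiber sequence $\cP_m\to\cH/\cJ_m\to\cT_m$ of Corollary \ref{cor.torsion}. Each $\RG(X,\wedge^iL_{X/\cO_K})$ is represented by a finite complex of finite free $\cO_K$-modules. By \eqref{eq.conj}, $\cP_m$ is thus a finite iterated extension of shifts of the crystals $(F^m)^*\bO\{-i\}$ for $0\leq i<d$. The $i$-th of them occurs with signed multiplicity $\chi_i$.

By Lemma \ref{lem.lines}(1), we have $(F^m)^*\cO\{-i\}=(\cJ_0\cdots\cJ_{m-1})^i\{-i\}$. This gives a map $(F^m)^*\bO\{-i\}\to\cO\{-i\}/\cJ_m$. The elements $\varphi^j(E)$ are pairwise coprime in $A$, so the value of its cone on $A$ has finite length. By Proposition \ref{prop.connection}(1), the cohomology of any twist of that cone has Euler characteristic zero. Hence $\RG(S^\Prism,\cP_m\{n\})$ has finite length, with Euler characteristic $\sum_i\chi_i\,\chi(h_m(\cO_K,n-i))$.

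It follows that $\cT_m\{n\}$ is admissible. Also $\Phi(\cP_m\{n\})=0$, because $\cP_m$ is perfect. Propositions \ref{prop.formal} and \ref{prop.recursion} now give
\begin{align}
\chi\bigl(\Phi(\cH\{n\}/\cJ_m)\bigr)&=\chi(h_m(X,n))-\sum_{i<d}\chi_i\,\chi(h_m(\cO_K,n-i))\notag\\
&=\chi(\cN^n(X))-\sum_{i<d}\chi_i\,\chi(\cN^{n-i}(\cO_K)).\label{eq.reduced}
\end{align}
The terms that are linear in $m$ have cancelled.

Write $\lambda_j(Y/R)=\chi(\RG(Y,\wedge^jL_{Y/R})[-j])$ whenever this complex has finite length. By Proposition \ref{prop.nygaard}(1),
\begin{align*}
\chi(\cN^n(X))&=\lambda_n(X/W)-e\sum_{i<d}\chi_i\,v_p(n-i),\\
\chi(\cN^{n-i}(\cO_K))&=\lambda_{n-i}(\cO_K/W)-e\,v_p(n-i).
\end{align*}
The transitivity triangle filters $\wedge^nL_{X/W}$ with graded pieces $\wedge^{n-i}L_{\cO_K/W}\otimes_{\cO_K}\wedge^iL_{X/\cO_K}$. For $i<n$ the first factor has finite length. Therefore
\[
\lambda_n(X/W)=\lambda_n(X/\cO_K)+\sum_{i<d}\chi_i\,\lambda_{n-i}(\cO_K/W).
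\]
Substituting into \eqref{eq.reduced} leaves $\lambda_n(X/\cO_K)$, which is $b(X)$ by \eqref{eq.bloch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}(2)]
Take $n\geq n_0+d$ divisible by $p$, and take $m$ large. By Theorem \ref{thm.finite} and Proposition \ref{prop.euler},
\[
\sum_i(-1)^i\rank_\Lambda H^i(\Phi(X))=\chi\bigl(\Phi(\cH/p)\bigr)=\chi\bigl(\Phi(\cH\{n\}/\cJ_m)\bigr)=b(X).\qedhere
\]
\end{proof}

\subsection{Applications to isolated singularities}

\begin{proof}[Proof of Theorem \ref{thm.main}(3)]
Since $X$ is regular and $k$ is perfect, $X$ is locally a hypersurface in a smooth $\cO_K$-scheme of relative dimension $d$. Locally, $L_{X/\cO_K}$ is then the complex $\cO_X\to\cO_X^d$ given by the partial derivatives $g_1,\dots,g_d$ of an equation. Their zero set is the non-smooth locus. For $i\geq d$, the complex $\wedge^iL_{X/\cO_K}[-i]$ is locally the Koszul complex of $g_1,\dots,g_d$, placed in degrees $[0,d]$. As $X$ is Cohen--Macaulay, its cohomology sheaves lie in degrees $[d-s,d]$. They are supported in dimension at most $s$. So its global cohomology lies in degrees $[d-s,d+s]$.

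The complex $\cT_0(A)$ is the $p$-completed colimit of iterated extensions of these complexes. It therefore lies in degrees $[d-s-1,d+s]$. Its cohomology in degree $d-s-1$ is a Tate module, hence torsion-free, and it vanishes by Corollary \ref{cor.torsion}.

The crystals $\cT_0\otimes\cI^a$ are admissible by Corollaries \ref{cor.torsion} and \ref{cor.admissible}. By Proposition \ref{prop.formal}, the complex
\[
\Phi(\cH\otimes\cI^a/\cI^{a+1})=\Phi(\cT_0\otimes\cI^a)
\]
has finite length and lies in degrees $[d-s,d+s]$. So $\Phi(\cH\otimes\cI^a)$ lies in the same degrees, and its cohomology is the inverse limit of the cohomology of the finite quotients.

For $a\geq0$ put $M_a=H^{d-s}(\Phi(\cH\otimes\cI^a))$. This is the kernel of $M_0\to H^{d-s}(\Phi(\cH/\cI^a))$. The $M_a$ thus form a decreasing sequence of submodules of $M_0$ with intersection zero. The $p$-torsion submodule $M_0[p]$ has finite length, so $M_a[p]=0$ for large $a$. On the other hand,
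\[
M_a[p]=H^{d-s-1}\bigl(\Phi(\cH\otimes\cI^a/p)\bigr).
\]
By Theorem \ref{thm.finite}, the length of this module is the same for all $a$ divisible by $p$. Hence $M_0[p]=0$, and $M_0$ is free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.local}]
We use Orgogozo's compactification of isolated singularities \cite{Or}. It gives a flat projective $\cO_K$-scheme $X$, smooth outside one closed point $x'$, such that $\widehat\cO_{X,x'}\simeq R$ as $\cO_K$-algebras. Then $X$ is regular, and we may take it to be connected.

Consider the map $\cH_X/\cI\to\cH_{\Spec R}/\cI$ and its twists by powers of $\cI$. By \eqref{eq.conj} and Proposition \ref{prop.formal}(2), $\Phi$ kills $\Fil_{d-1}$ on both sides. The map $\cO_{X,x'}\to R$ is flat, and it is relatively perfect modulo $\pi$. Its $p$-completed cotangent complex therefore vanishes. For $i\geq d$, the cohomology sheaves of $\wedge^iL_{X/\cO_K}$ have finite length and are supported at $x'$. So the map is an isomorphism on $\gr_i$ for $i\geq d$. It follows that $\Phi(X)\simeq\Phi(\Spec R)$.

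If $X$ is smooth, then $\Phi(X)=0$ and $\mu=0$. Otherwise Theorem \ref{thm.main} applies with $s=0$. It shows that $\Phi(X)$ is a free module of rank $(-1)^db(X)$ placed in degree $d$. The $g_i$ form a regular sequence at $x'$, so $\wedge^dL_{X/\cO_K}$ is the module $R/(g_1,\dots,g_d)$. This module has length $\mu$, and \eqref{eq.bloch} gives $(-1)^db(X)=\mu$.
\end{proof}

\begin{thebibliography}{AHLB}

\bibitem[AM]{AM} T. Abe and A. Marmora, \emph{Product formula for $p$-adic epsilon factors}, J. Inst. Math. Jussieu 14 (2015).

\bibitem[Ach]{Ach} P. Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. 210 (2017).

\bibitem[AGH]{AGH} V. Angeltveit, T. Gerhardt and L. Hesselholt, \emph{On the $K$-theory of truncated polynomial algebras over the integers}, J. Topol. 2 (2009).

\bibitem[AHLB]{AHLB} J. Ansch\"utz, B. Heuer and A.-C. Le Bras, \emph{$v$-vector bundles on $p$-adic fields and Sen theory via the Hodge--Tate stack}, arXiv:2211.08470.

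\bibitem[AKN]{AKN} B. Antieau, A. Krause and T. Nikolaus, \emph{On the $K$-theory of $\Z/p^n$}, arXiv:2405.04329.

\bibitem[BP]{BP} D. Beraldo and M. Pippi, \emph{Proof of the Deligne--Milnor conjecture}, arXiv:2410.02327.

\bibitem[Bh1]{Bh1} B. Bhatt, \emph{Torsion in the crystalline cohomology of singular varieties}, Doc. Math. 19 (2014).

\bibitem[Bh2]{Bh2} B. Bhatt, \emph{Torsion completions are bounded}, J. Pure Appl. Algebra 223 (2019).

\bibitem[BL1]{BL1} B. Bhatt and J. Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BL2]{BL2} B. Bhatt and J. Lurie, \emph{The prismatization of $p$-adic formal schemes}, arXiv:2201.06124.

\bibitem[BM]{BM} B. Bhatt and A. Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math. Pi 11 (2023).

\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[Bl]{Bl} S. Bloch, \emph{Cycles on arithmetic schemes and Euler characteristics of curves}, Proc. Sympos. Pure Math. 46 (1987).

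\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

\bibitem[Dr]{Dr} V. Drinfeld, \emph{Prismatization}, Selecta Math. 30 (2024).

\bibitem[FM]{FM} M. Flach and B. Morin, \emph{Compatibility of special value conjectures with the functional equation of zeta functions}, Doc. Math. 26 (2021).

\bibitem[GLQ]{GLQ} M. Gros, B. Le Stum and A. Quir\'os, \emph{Absolute calculus and prismatic crystals on cyclotomic rings}, arXiv preprint, 2023.

\bibitem[KS]{KS} K. Kato and T. Saito, \emph{On the conductor formula of Bloch}, Publ. Math. IH\'ES 100 (2004).

\bibitem[La]{La} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[Liu]{Liu} Z. Liu, \emph{A stacky approach to prismatic crystals via $q$-prism charts}, arXiv preprint, 2025.

\bibitem[Mo]{Mo} B. Morin, \emph{Topological Hochschild homology and zeta-values}, arXiv:2011.11549.

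\bibitem[OV]{OV} A. Ogus and V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).

\bibitem[Or]{Or} F. Orgogozo, \emph{Conjecture de Bloch et nombres de Milnor}, Ann. Inst. Fourier 53 (2003).

\bibitem[SS]{SS} C. Sabbah and M. Saito, \emph{Kontsevich's conjecture on an algebraic formula for vanishing cycles of local systems}, Algebr. Geom. 1 (2014).

\bibitem[Sa]{Sa} T. Saito, \emph{Parity in Bloch's conductor formula in even dimension}, J. Th\'eor. Nombres Bordeaux 16 (2004).

\end{thebibliography}

\end{document}
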